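\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Sp}{\mathrm{Sp}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[The strong monodromy conjecture for homogeneous surfaces]{Peripheral Complex, Bernstein--Sato Roots, and the Strong Monodromy Conjecture for Homogeneous Surfaces}
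\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a homogeneous polynomial in three variables, not necessarily reduced. We prove the strong monodromy conjecture for $f$: every pole of its motivic zeta function is a root of its Bernstein--Sato polynomial. No condition is imposed on the singularities of the projective curve $f=0$. The main tool works in any number of variables, and shows that each divisor on the log canonical modification of a hypersurface gives a root of the Bernstein--Sato polynomial. In particular, $-m/d$ is a root for every form of degree $d$ in $m$ variables whose projective complement is of log general type.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $f\in\C[z_1,\dots,z_m]$ be non-constant, with Bernstein--Sato polynomial $b_f(s)$. A divisor $E$ on a log resolution of $f$ has a multiplicity $N_E$ and a log discrepancy $\nu_E$. The poles of the zeta functions of $f$ are among the numbers $-\nu_E/N_E$. The \emph{strong monodromy conjecture} of Igusa and Denef--Loeser \cite{DL1,DL2} predicts that the actual poles are roots of $b_f$. Its weak form asks only that their exponentials be local monodromy eigenvalues.

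Loeser proved the strong form for plane curves \cite{Lo1} (see also \cite{Bl}), and for Newton non-degenerate polynomials under non-resonance conditions \cite{Lo2}. For homogeneous polynomials in three variables, the weak form was established by Artal Bartolo, Cassou-Nogu\`es, Luengo and Melle Hern\'andez \cite{ACLM}, following work of Rodrigues and Veys \cite{RV}. The difficulty in the strong form is the candidate pole $-3/d$, where $d=\deg f$. Budur, Saito and Yuzvinsky \cite{BSY} treated reduced unions of lines. Recently, Bath and Veys \cite{BV} treated all $f$ whose reduced projective curve has only quasi-homogeneous singularities; see also Saito \cite{Sa}. To our knowledge, this is the best previous result in three variables. In another direction, Budur, Musta\c{t}\u{a} and Teitler \cite{BMT} reduced the case of hyperplane arrangements to their $n/d$-conjecture. This was proved for tame arrangements by Walther \cite{Wal}, and in general by Davis and Yang \cite{DY}.

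Loeser's method detects the root $-\nu_E/N_E$ by a residue class in the cohomology of a local system $\cL$ on an open subset of $E$. Non-resonance is needed in order to identify the two extensions $j_!\cL$ and $Rj_*\cL$. The cone of $j_!\cL\to Rj_*\cL$ is the \emph{peripheral complex} of Cappell and Shaneson \cite{CS}. Liu and Maxim \cite{LM} studied it for all powers of $f$ at once. It is then a torsion complex which contains the nearby cycles of $f$, and the duality between the two extensions measures what is lost in passing from one to the other.

Our argument with $\cD$-modules has some similar features. Instead of assuming that the peripheral complex vanishes, we work over $\C[s]$ with an extension lying between $j_!$ and $Rj_*$, chosen by means of an ample divisor. Its quotient along $E$ is torsion and detects the root, while duality shows that the direct image creates no further torsion.

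\subsection{Main results}
Let $\cM$ be the Grothendieck ring of complex varieties, with the class $\LL$ of the affine line inverted. Let $Z_f(T)$ be the (naive) motivic zeta function of $f$, and $Z_{f,0}(T)$ its local version at the origin. Our main result is the following (see Section \ref{final}).

\begin{thm}\label{main}
Let $f\in\C[x,y,z]$ be any non-constant homogeneous polynomial. Then $Z_f(T)$ and $Z_{f,0}(T)$ belong to the ring
$$\cM[T]\Big[\frac{1}{1-\LL^{-\nu}T^N}\ :\ \nu,N\in\Z_{>0},\ b_f(-\nu/N)=0\Big].$$
Every pole of the global or local topological zeta function of $f$ is a root of $b_f$.
\end{thm}

The roots are supplied by the next theorem, which has no restriction on the dimension and no non-resonance hypothesis (see Section \ref{roots}).

\begin{thm}\label{root}
Let $f\in\C[z_1,\dots,z_m]$ be non-constant, let $\pi:Z\to\C^m$ be a projective log resolution of $f$, and let $E$ be a component of the reduced total transform $D$ of $\{f=0\}$. Assume that
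$$K_Z+D\sim_\Q A+G,$$
where $A$ is a $\pi$-ample $\Q$-divisor and $G$ is an effective $\Q$-divisor not containing $E$. Then $b_f(-\nu_E/N_E)=0$.
\end{thm}

The hypothesis holds for every boundary divisor of the log canonical modification of the reduced hypersurface (Remark \ref{lc}). For homogeneous polynomials we get the following extension of the $n/d$-conjecture to arbitrary hypersurfaces.

\begin{cor}\label{nd}
Let $f$ be homogeneous of degree $d$ in $m\geq2$ variables. If $\PP^{m-1}\setminus\{f=0\}$ is of log general type, then $b_f(-m/d)=0$.
\end{cor}

Theorem \ref{main} concerns the location of the poles. We do not compare their orders with the multiplicities of the roots, and we do not consider zeta functions twisted by characters.

Three ideas come from earlier work. The use of direct images from a resolution to study $b_f$ is due to Kashiwara \cite{Kas}. The use of vanishing theorems to prove that a residue class is non-zero is due to Loeser \cite{Lo2}. The regularized principal values of Section \ref{pv}, and the study of their behaviour under blow-ups, follow Veys \cite{Ve}.

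\subsection{Summary}
Section \ref{prelim} fixes notation and states the vanishing theorem that we need. Theorem \ref{root} and Corollary \ref{nd} are proved in Section \ref{roots}. In Section \ref{curves} we show that, in three variables, $b_f(-3/d)\neq0$ forces a certain multivalued $2$-form to be exact. Section \ref{pv} introduces the principal value of such a form, and Section \ref{fib} proves that it vanishes. Section \ref{final} completes the proof of Theorem \ref{main}.

\section{Preliminaries}\label{prelim}

\subsection{Bernstein--Sato polynomials and zeta functions}
Let $\cD$ denote the Weyl algebra of $\C^m$, or the corresponding sheaf. Recall that $b_f$ is the monic polynomial of least degree such that
\begin{equation}\label{fe}
P(s)f^{s+1}=b_f(s)f^s\quad\text{for some }P(s)\in\cD[s].
\end{equation}
The negative of the log canonical threshold of $f$ is a root of $b_f$ \cite[Theorem 10.6]{Ko}. If $f$ is homogeneous, then on $\{z_i\ne0\}$ it is a unit times the pull-back of $f|_{z_i=1}$. So the Bernstein--Sato polynomial of $f|_{z_i=1}$ divides $b_f$.

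For a simple normal crossing (snc) divisor $D=\sum D_i$, let $D_I^\circ$ be the set of points lying exactly on the components $D_i$ with $i\in I$. On a log resolution $\pi$, let $N_i$ and $\nu_i-1$ be the orders along $D_i$ of $\pi^*f$ and of $\pi^*dz$, where $dz=dz_1\wedge\dots\wedge dz_m$. Then \cite{DL2}
\begin{equation}\label{zeta}
Z_f(T)=\LL^{-m}\sum_I[D_I^\circ]\prod_{i\in I}\frac{\LL-1}{\LL^{\nu_i}T^{-N_i}-1}.
\end{equation}
For $Z_{f,0}$, one intersects the strata with $\pi^{-1}(0)$. The topological zeta functions are obtained by setting $T=\LL^{-s}$, letting $\LL\to1$, and taking Euler characteristics.

\subsection{Logarithmic complexes and the peripheral complex}
Let $D$ be an snc divisor on a smooth variety $Z$. Let $\cE$ be a line bundle with an integrable logarithmic connection, with residue $\alpha_i$ along $D_i$. The residue of $\cE(-D_i)$ along $D_i$ is then $\alpha_i+1$. Set
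$$\DR(\cE)=\Omega_Z^\bullet(\log D)\otimes\cE.$$
We use the Zariski topology unless otherwise stated. The next lemma is standard (cf. \cite[\S2]{EV}), and it remains valid after extending scalars from $\C$ to $\C(s)$.

\begin{lem}\label{qis}
Let $\cF$ be a left $\cD_Z$-module which is locally free over $\cO_Z$.
\begin{enumerate}
\item[(a)] If $\alpha_i\ne0$, then $\DR(\cE(-D_i)\otimes\cF)\to\DR(\cE\otimes\cF)$ is a quasi-isomorphism.
\item[(b)] If $\alpha_i\notin\Z_{>0}$, then $\DR(\cE\otimes\cF)\to\DR(\cE(*D_i)\otimes\cF)$ is a quasi-isomorphism.
\item[(c)] If $\alpha_i=0$, the Poincar\'e residue is a morphism from $\DR(\cE\otimes\cF)$ to $\DR((\cE\otimes\cF)|_{D_i})[-1]$. The target is formed with the divisor $(D-D_i)|_{D_i}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $x$ be a local equation of $D_i$. On the cokernel in (a), contraction with $x\partial_x$ is a homotopy between $0$ and multiplication by $\alpha_i$. This gives (a), and also (c). For (b), apply (a) to $\cE(kD_i)$ for all $k\geq1$.
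\end{proof}

In the analytic topology, let $\cL$ be the local system of flat sections on $Z\setminus D$, and let $j$ be the inclusion of $Z\setminus D$ in $Z$. There are morphisms
\begin{equation}\label{between}
j_!\cL\longrightarrow\DR(\cE)\longrightarrow Rj_*\cL .
\end{equation}
The first is an isomorphism if no $\alpha_i$ lies in $\Z_{\le0}$, and the second if no $\alpha_i$ lies in $\Z_{>0}$. The cone of their composition is the peripheral complex.

\subsection{A vanishing theorem}
We need the logarithmic Akizuki--Nakano theorem for $\Q$-divisors \cite{AMPW} (cf. \cite[\S6]{EV}).

\begin{thm}\label{AN}
Let $Z$ be a smooth variety of dimension $m$ with an snc divisor $D$, and let $\pi:Z\to Y$ be a projective morphism to an affine variety. Let $A$ be a $\pi$-ample $\Q$-divisor whose fractional part is supported on $D$. Then
$$R^q\pi_*\big(\Omega_Z^p(\log D)\otimes\cO(\lceil A\rceil-D)\big)=0\quad\text{for }p+q>m.$$
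If $Y$ is a point, this says by Serre duality that
$$H^q\big(Z,\Omega_Z^p(\log D)\otimes\cO(-\lceil A\rceil)\big)=0\quad\text{for }p+q<m.$$
\end{thm}

The relative statement follows from the absolute one in the usual way. One compactifies, adds to $A$ the pull-back of a sufficiently ample divisor, and applies Serre vanishing.

\section{Roots of the Bernstein--Sato polynomial}\label{roots}

In this section $Y=\C^m$, and $\pi:Z\to Y$ is a projective birational morphism with $Z$ smooth. The snc divisor $D=\sum D_i$ contains the exceptional locus and $\pi^{-1}(f=0)$. We allow components with $N_i=0$. For a logarithmic connection $\cE$ of rank one, set
$$\Sp(\cE)=\DR(\cE\otimes\pi^*\cD)[m].$$
This is a complex of right $\pi^{-1}\cD$-modules.

\begin{lem}\label{dual}
Let $Y^\circ\subset Y$ be an open set on which
\begin{equation}\label{V}
R^q\pi_*\big(\Omega^p_Z(\log D)\otimes\cE^\vee(-D)\big)=0\quad\text{for }p+q>m.
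\end{equation}
Then $\HH^k(\pi^{-1}Y^\circ,\Sp(\cE))=0$ for $k<0$.
\end{lem}
\begin{proof}
Put $M(\cE)=\DR(\cE\otimes\cD_Z)[m]$, so that $R\pi_*\Sp(\cE)$ is the $\cD$-module direct image $\pi_+M(\cE)$. In local coordinates adapted to $D$, the complex $M(\cE)$ is the Koszul complex of $m$ commuting operators whose symbols $x_1\xi_1,\dots,x_r\xi_r,\xi_{r+1},\dots,\xi_m$ form a regular sequence. So it is a holonomic module placed in degree $0$. The perfect pairing
$$\Omega_Z^p(\log D)\otimes\Omega_Z^{m-p}(\log D)(-D)\to\Omega_Z^m$$
identifies its dual with $M(\cE^\vee(-D))$.

Since $\pi^*\cD$ is a free $\cO_Z$-module, \eqref{V} shows that $\pi_+M(\cE^\vee(-D))$ has no cohomology in positive degrees on $Y^\circ$. Duality commutes with proper direct images and is exact on holonomic modules \cite[\S\S2.6--2.7]{HTT}. Hence $\pi_+M(\cE)$ has no cohomology in negative degrees on $Y^\circ$, and the claim follows.
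\end{proof}

Now fix integers $a_i$ such that
\begin{equation}\label{ai}
a_i\leq\nu_i\ \text{ for all }i,\qquad a_i\leq0\ \text{ if }N_i=0.
\end{equation}
Let $\cE_s=\cO_Z(-\sum a_iD_i)[s]f^s$, with the connection $\nabla f^s=s\,d\log f\cdot f^s$. Its residues are $a_i+N_is$. By \eqref{ai}, $\pi^*dz\cdot f^s$ is a section of the top term of $\DR(\cE_s)$.

Let $E=D_0$ be a component with $N_0>0$ and $a_0=\nu_0$, and set $s_0=-\nu_0/N_0$. The specialization $\cE_{s_0}$ has residue $0$ along $E$. The Poincar\'e residue $\sigma$ of $\pi^*dz\cdot f^{s_0}$ is a non-zero section of the top term of $\DR(\cE_{s_0}|_E)$.

\begin{prop}\label{key}
Assume that \eqref{V} holds for $\cE_{s_0}$ on an open set $Y^\circ$ such that $\pi^{-1}Y^\circ$ is either $Z$ or $Z\setminus E$. If $b_f(s_0)\neq0$, then $\sigma\otimes1$ has class zero in
$$\HH^{m-1}\big(E,\DR((\cE_{s_0}\otimes\pi^*\cD)|_E)\big).$$
\end{prop}
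\begin{proof}
Consider the right $\cD[s]$-module $\mathbf H=\HH^0(Z,\Sp(\cE_s))$. For $h\in\cO(Y)$, let $u_h\in\mathbf H$ be the class of $\pi^*(h\,dz)f^s\otimes1$.

We first show that $s-s_0$ acts injectively on $\mathbf H$. Its kernel is a quotient of $\HH^{-1}(Z,\Sp(\cE_{s_0}))$. By Lemma \ref{qis}(b), this group does not change if $E$ is removed from $Z$. So it vanishes by Lemma \ref{dual}.

Next, $\pi$ identifies $Z\setminus D$ with an open subset $Y'$ of $Y$. Restriction to it gives a $\cD[s]$-linear map
$$\mathbf H\to\Gamma(Y',\Omega^m_Y)[s]f^s .$$
By \eqref{ai}, none of the residues $a_i+N_is\in\C(s)$ is a positive integer. Lemma \ref{qis}(b) then shows that this map is bijective after tensoring with $\C(s)$. So its kernel is $\C[s]$-torsion.

Let $P^*$ be the formal adjoint of the operator in \eqref{fe}. The element $u_1b_f(s)-u_fP^*$ lies in this kernel, so it is killed by a non-zero polynomial $c(s)$. By the first step, we may assume that $c(s_0)\neq0$.

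Finally, set $s=s_0$ and take the residue along $E$. This is a $\cD$-linear map. It sends $u_1$ to $[\sigma\otimes1]$, and it sends $u_f$ to zero because $f$ vanishes on $E$. Therefore $c(s_0)b_f(s_0)[\sigma\otimes1]=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{root}]
Write $D_f$ for the reduced total transform of $\{f=0\}$. We may take $A=K_{Z/Y}+D_f-G$.

Let $\mu:Z'\to Z$ be a log resolution of $D_f+G$ and of the exceptional locus. The divisor $K_{Z'/Y}+D'_f-\mu^*(K_{Z/Y}+D_f)$ is effective and $\mu$-exceptional. Subtracting a suitable small effective $\mu$-exceptional divisor from $\mu^*A$ gives a divisor which is ample over $Y$. So the hypothesis still holds on $Z'$. We may thus assume that $D_f$, $G$ and the exceptional locus lie in an snc divisor, which we now call $D$.

Write $\lceil A\rceil=\sum a_iD_i$. Then $a_i\le\nu_i$, with equality for $E$. Over $Y\setminus\{f=0\}$, the divisor $A$ is $\pi$-ample and $\pi_*A\leq0$. Hence $A\leq0$ there, by the negativity lemma \cite[Lemma 3.39]{KM}. This proves \eqref{ai}. Condition \eqref{V} holds on all of $Y$ by Theorem \ref{AN}. In view of Proposition \ref{key}, it remains to show that $[\sigma\otimes1]\neq0$.

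Let $k=\dim\pi(E)$. Choose linear coordinates such that $(z_1,\dots,z_k)$ is a finite map on $\pi(E)$, and let $g:E\to S=\C^k$ be the induced projective morphism. Shrink $S$ to an affine open set over which $E$ and all its strata are smooth. The quotient of $\cD$ by $\sum_{i>k}\cD\partial_i$ gives a map of connections $\pi^*\cD|_E\to g^*\cD_S$. Moreover, the inclusion of the relative logarithmic de Rham complex
$$g^*\Omega^k_S\otimes\DR_{E/S}(\cE_{s_0}|_E)[-k]\longrightarrow\DR(\cE_{s_0}|_E\otimes g^*\cD_S)$$
is a quasi-isomorphism. To see this, filter by the order of operators. The graded complex is the Koszul complex of $dz_1,\dots,dz_k$, and these forms are part of a local basis of the logarithmic $1$-forms on $E$.

So it is enough to show that $\sigma$ has non-zero class in the hypercohomology of the relative complex. The fibres of $g$ have dimension $r=m-1-k$, and $A$ is ample on them. Since $A$ has an integral coefficient along $E$, the fractional part of its restriction to a fibre is supported on the boundary of that fibre. Theorem \ref{AN} gives
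$$R^qg_*\big(\Omega^p_{E/S}(\log)\otimes\cE_{s_0}|_E\big)=0\quad\text{for }p+q<r.$$
Thus no differential of the Hodge spectral sequence reaches the space of sections of the top term. As $\sigma\neq0$, its class is non-zero.
\end{proof}

\begin{remark}\label{lc}
Let $(Y_{lc},D_{lc})$ be the log canonical modification \cite{OX} of $Y$ with the reduced hypersurface as boundary. Choose $Z$ with a morphism $\mu:Z\to Y_{lc}$. Then $K_Z+D$ is the sum of $\mu^*(K_{Y_{lc}}+D_{lc})$ and an effective $\mu$-exceptional divisor, and $K_{Y_{lc}}+D_{lc}$ is ample over $Y$. At the generic point of a component $E$ of $D_{lc}$ the map $\mu$ is an isomorphism, so there is an anti-effective $\mu$-ample divisor not containing $E$. Hence Theorem \ref{root} applies to $E$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{nd}]
Let $X\to\PP^{m-1}$ be a log resolution of $\{f=0\}$, with reduced total transform $D$. Let $p:Z\to X$ be the total space of the pull-back of $\cO(-1)$. Then $Z\to\C^m$ is a log resolution of $f$ with boundary $D_Z=E+p^{-1}D$, where the zero section $E$ has $(N_E,\nu_E)=(d,m)$. We have $K_Z+D_Z\sim p^*(K_X+D)$.

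By Kodaira's lemma, $K_X+D\sim_\Q A+G$ with $A$ ample and $G$ effective. Since $p$ is affine, $p^*A$ is ample, and $p^*G$ does not contain $E$. Now apply Theorem \ref{root}.
\end{proof}

The complement of an essential indecomposable arrangement is of log general type \cite{HKT}. So Corollary \ref{nd} also gives a new proof of the $n/d$-theorem of \cite{DY}. The next example, which is not used later, shows that the peripheral complex cannot be ignored.

\begin{example}
Take the six lines of the braid arrangement, with triple points $123$, $145$, $246$, $356$. Give them the multiplicities $1,2,4,3,3,8$, so that $3/d=1/7$. On the blow-up of the triple points, the only integral residues $\nu_i-N_i/7$ are equal to $1$, and they occur over $123$ and $145$. By \eqref{between}, the class of $\sigma$ lies in $H^2_c(U,\cL)$, where $U$ is the complement of the lines.

The description of the characteristic variety in \cite{CoS} gives $H^1(U,\cL^{\pm1})=0$, so $\dim H^2_c(U,\cL)=\chi(U)=2$. The first cohomology of the peripheral complex also has dimension $2$, and it injects into $H^2_c(U,\cL)$. Thus $\sigma$ has class zero in $H^2(U,\cL)$, although $b_f(-1/7)=0$ by Corollary \ref{nd}.
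\end{example}

\section{Homogeneous polynomials in three variables}\label{curves}

From now on, $f\in\C[x,y,z]$ is homogeneous of degree $d$. Let $\mu:X\to\PP^2$ be the minimal sequence of blow-ups for which the reduced total transform $D$ of $\{f=0\}$ is snc. The \emph{valence} of a component $D_i$ is $v_i=D_i\cdot(D-D_i)$. We call $D_i$ \emph{essential} if it is not exceptional, or if $v_i\geq3$. Part (b) of the following lemma is Loeser's theorem for curves.

\begin{lem}\label{min}
\begin{enumerate}
\item[(a)] $R^1\mu_*\cO(2K_X+D)=0$.
\item[(b)] If $D_i$ is essential, then $b_f(-\nu_i/N_i)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
A \emph{twig} is a maximal chain $W=W_1+\dots+W_r$ of exceptional curves of valences $1,2,\dots,2$. By minimality, $W_k^2\leq-2$ for all $k$. Write $\det W$ for the absolute value of the determinant of its intersection matrix. Give $W_k$ the coefficient
$$\det(W_{k+1}+\dots+W_r)/\det W\in(0,1),$$
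and let $G$ be the sum over all twigs. Then $P=K_X+D-G$ has degree zero on every exceptional curve of valence at most $2$.

Let $D_i$ be exceptional with $v_i\geq3$. It meets at most $v_i-1$ twigs, because $D$ is connected and contains a non-exceptional curve. Hence
$$P\cdot D_i=v_i-2-\sum_{W\cap D_i\neq\emptyset}\frac1{\det W}\ \geq\ \frac{v_i-3}{2}.$$
If $P\cdot D_i=0$, then $D_i$ meets two twigs which are single $(-2)$-curves. Half their sum would have integral degree on every exceptional curve, contradicting the unimodularity of the exceptional lattice. So $P\cdot D_i>0$.

Thus $P$ is $\mu$-nef and $\lceil P\rceil=K_X+D$. The relative Kawamata--Viehweg theorem gives (a).

For (b), the case of a non-exceptional curve is seen at a general point of that curve. By negative definiteness, there is an effective divisor $G'$, supported on the exceptional curves of valence at most $2$, with negative degree on each of them. Then $P-\varepsilon G'$ is $\mu$-ample for small $\varepsilon>0$. Apply Theorem \ref{root} to the dehomogenizations of $f$.
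\end{proof}

A \emph{multivalued $2$-form} on a smooth surface is an $r$-th root of a non-zero rational section of $K^{\otimes r}$, for some $r\geq1$. Given such a form $\omega$ and a curve $\Gamma$ on the surface or on a blow-up of it, we write $\alpha_\Gamma=1+\mathrm{ord}_\Gamma\,\omega$.

\begin{definition}
A \emph{triple} $(X,D,\omega)$ consists of a smooth projective rational surface $X$, an snc divisor $D$ with affine complement, and a multivalued $2$-form $\omega$ without zeros or poles outside $D$. We require that at least one of the numbers $\alpha_i=\alpha_{D_i}$ be negative.
\end{definition}

The divisor $D$ of a triple is connected, and $K_X+D\sim_\Q\sum\alpha_iD_i$. The line bundle $M=\cO(-K_X-D)$ has a logarithmic connection for which $\omega^{-1}$ is flat, and its residues are the $\alpha_i$. The top term of $\DR(M)$ is $\cO_X$, and its section $1=\omega\otimes\omega^{-1}$ represents $\omega$. We call the triple \emph{exact} if this section has class zero in $\HH^2(X,\DR(M))$.

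On the resolution $X$ of $\{f=0\}$, consider
$$\omega_f=f^{-3/d}\,(x\,dy\wedge dz+y\,dz\wedge dx+z\,dx\wedge dy).$$
For this form, $\alpha_i=\nu_i-3N_i/d$.

\begin{prop}\label{exact}
If $b_f(-3/d)\neq0$, then $(X,D,\omega_f)$ is an exact triple and $K_X+D$ is not big.
\end{prop}
\begin{proof}
Use the resolution $\pi:Z\to\C^3$ from the proof of Corollary \ref{nd}. If all $\alpha_i$ were non-negative, the log canonical threshold of $f$ would be $3/d$, and $-3/d$ would be a root. So we have a triple. By Corollary \ref{nd}, $K_X+D$ is not big.

Apply Proposition \ref{key} to the zero section $E\cong X$, with $a_i=\nu_i$ for all $i$ and $Y^\circ=\C^3\setminus\{0\}$. Here $\cE_{s_0}^\vee(-D_Z)\cong K_Z$. Over $Y^\circ$, the map $\pi$ is a flat base change of $\mu$, so its fibres have dimension at most one. Hence the only case of \eqref{V} to check is $(p,q)=(3,1)$, and this is Lemma \ref{min}(a).

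We conclude that $[\sigma\otimes1]=0$. The map $\pi^*\cD\to\cO_Z$ given by $Q\mapsto Q(1)$ is compatible with the connections, so $[\sigma]=0$ in $\HH^2(E,\DR(\cE_{s_0}|_E))$. Finally, the residue of $f^{-3/d}dx\wedge dy\wedge dz$ along $E$ is a non-zero multiple of $\omega_f$. So $\cE_{s_0}|_E$ is $M$ and $\sigma$ is the section $1$, up to a constant.
\end{proof}

\section{Principal values of multivalued forms}\label{pv}

Let $(X,D,\omega)$ be any triple. A component of $D$ is \emph{null} if $\alpha_i=0$. The triple is \emph{tame} if each null component is rational, has valence $1$ or $2$, and meets no other null component.

\begin{lem}\label{tame}
An exact triple is tame.
\end{lem}
\begin{proof}
Let $E$ be null, and set $D_E=(D-E)|_E$. This divisor is non-zero, since $D$ is connected and has a component with $\alpha_i<0$. By Lemma \ref{qis}(c), the section $1$ has class zero in $\HH^1(E,\DR(M|_E))$. So $1=\nabla\xi$ for a global section $\xi$ of $M|_E=\cO(-K_E-D_E)$. In particular $\deg(K_E+D_E)\leq0$. Hence $E$ is rational, of valence $1$ or $2$.

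In valence $1$, adjunction shows that the neighbour of $E$ has $\alpha=-1$. In valence $2$, the neighbours have exponents $a$ and $-a$, and the residue of $\omega$ is a multiple of $t^a\,dt/t$ for a suitable coordinate $t$ on $E$. Then $\xi$ is a multiple of $t\partial_t$, and $\nabla(t\partial_t)=\pm a$. So $a\neq0$.
\end{proof}

We modify triples in two ways. We may blow up a point of $D$ and add the exceptional curve $B$ to the boundary. Then $\alpha_B=\alpha_i+\alpha_j$ if the point is a node $D_i\cap D_j$, and $\alpha_B=\alpha_i+1$ if it lies only on $D_i$. We may also add to $D$ a curve $\Gamma$ such that $D+\Gamma$ is snc, and then $\alpha_\Gamma=1$.

A blow-up is \emph{admissible} if its centre is a node of $D$, or a point of a component which is not null.

\begin{lem}\label{moves}
Let $(X,D,\omega)$ be exact.
\begin{enumerate}
\item[(a)] An admissible blow-up of it is exact.
\item[(b)] Let $\Gamma\not\subset D$ be a smooth rational curve which meets a null component. Assume that $D+\Gamma$ is snc, $\Gamma^2<0$ and $\Gamma\cdot D\leq2$. Then $(X,D+\Gamma,\omega)$ is exact.
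\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $\rho$ be the blow-up and $M'$ the bundle of the new triple. By pull-back, $\omega$ has class zero in $\HH^2(\DR(\rho^*M))$. At a node we have $M'=\rho^*M$. At a smooth point of $D$ on $D_i$ we have $M'=\rho^*M(-B)$, and $\rho^*M$ has residue $\alpha_i\ne0$ along $B$. In that case apply Lemma \ref{qis}(a).

(b) There is an exact sequence of complexes
$$0\to\Omega_X^\bullet(\log(D+\Gamma))\otimes M(-\Gamma)\to\DR(M)\to\DR(M|_\Gamma)\to0,$$
whose first term is the complex of the new triple. So it suffices to show that $\HH^1(\Gamma,\DR(M|_\Gamma))=0$.

If $\Gamma\cdot D=1$, the only residue of $M|_\Gamma$ is $0$. The complex is then $\cO\to\cO(-1)$, and the claim is clear.

If $\Gamma\cdot D=2$, the residues are $0$ and $k=(K_X+D)\cdot\Gamma=-\Gamma^2>0$. Place them at $t=0$ and $t=\infty$. The complex becomes $t\partial_t:\cO(-k\cdot\infty)\to\cO(-k\cdot\infty)$. This sheaf has no sections, and its first cohomology has the basis $t^j$, $-k<j<0$, on which $t\partial_t$ is bijective.
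\end{proof}

Now fix a real number $q>1$. A \emph{weight} on a triple is a family of complex numbers $u_i$ such that $|u_i|=q^{\alpha_i}$ and
\begin{equation}\label{wt}
\prod_iu_i^{D_i\cdot\Gamma}=q^{(K_X+D)\cdot\Gamma}\quad\text{for every curve }\Gamma\subset X.
\end{equation}
A weight extends uniquely to a blow-up, by $u_B=u_iu_j$ or $u_B=qu_i$, and every weight on the blow-up arises in this way. It extends to an added curve by $u_\Gamma=q$.

For $u_i\neq1$, put $w_i=(q-1)/(u_i-1)$. Note that $u_i=q$ gives $w_i=1$, and that
\begin{equation}\label{id}
q-1+w_i+w_j=w_iw_j\,\frac{u_iu_j-1}{q-1}.
\end{equation}
For $\kappa\in\Z$, let $[\kappa]_u$ denote the Laurent polynomial $(u^\kappa-1)/(u-1)$.

Assume that the triple is tame and that all components of $D$ are rational. The class of each stratum $D_I^\circ$ is then a polynomial in $\LL$, whose value at $q$ we denote by $|D_I^\circ|$. Let $E$ be a null component, with $E^2=-\kappa$, and let $u',u''$ be the weights of its neighbours. If $E$ has valence $1$, we set $u''=q$. For $\Gamma=E$, relation \eqref{wt} reads $u'u''=u_E^\kappa$. If $u_E\ne1$, then \eqref{id} shows that the strata contained in $E$ contribute to $\sum_I|D_I^\circ|\prod_{i\in I}w_i$ the amount
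\begin{equation}\label{reg}
w_E\,(q-1+w'+w'')=w'w''\,[\kappa]_{u_E}.
\end{equation}
The right-hand side also makes sense when $u_E=1$.

\begin{definition}
The \emph{principal value} $\Phi(u)$ is the sum $\sum_I|D_I^\circ|\prod_{i\in I}w_i$, in which the contribution of the strata contained in each null component is replaced by the right-hand side of \eqref{reg}.
\end{definition}

\begin{lem}\label{inv}
Suppose that two tame triples with rational boundary components differ by a blow-up at a point of the boundary, or by the addition of a curve. Then corresponding weights have the same principal value.
\end{lem}
\begin{proof}
An added curve has $w=1$. If it meets a null component, that component had valence $1$, and the curve takes the place of the missing neighbour. So $\Phi$ is unchanged. For the same reason, a smooth point of $D$ can be treated as a node whose second branch has weight $q$.

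Consider then a node $D_i\cap D_j$. If neither branch is null, its term $w_iw_j$ is replaced by $w_B(q-1+w_i+w_j)$, or by $w_iw_j[1]_{u_B}$ when $B$ is null. Both are equal to $w_iw_j$.

If $D_i=E$ is null, put $u=u_E$. Then $u_B=uu_j$ and $u_ju''=u^\kappa$, and we must check that
$$w_jw''[\kappa]_u=w_Bw''[\kappa+1]_u+w_B(q-1+w_j).$$
After clearing denominators, this becomes
$$(uu_j-1)[\kappa]_u=(u_j-1)[\kappa+1]_u+u^\kappa-u_j.$$
It follows from $[\kappa+1]_u=u[\kappa]_u+1=[\kappa]_u+u^\kappa$.
\end{proof}

\section{Vanishing of the principal value}\label{fib}

The goal of this section is the following result.

\begin{thm}\label{van}
Let $(X,D,\omega)$ be an exact triple such that $K_X+D$ is not big. Then all components of $D$ are rational, and $\Phi(u)=0$ for every weight $u$.
\end{thm}

A \emph{ruling} is a morphism $X\to\PP^1$ with general fibre $F\cong\PP^1$. Recall that a singular fibre is an snc tree of rational curves of negative self-intersection. It contains a $(-1)$-curve, and each such curve meets at most two other components. A $(-1)$-curve of multiplicity one meets only one other component, and it is not the only $(-1)$-curve in its fibre. We call a ruling \emph{good} if the horizontal part of $D$ consists of one or two sections.

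\begin{prop}\label{good}
The conclusion of Theorem \ref{van} holds for every exact triple with a good ruling.
\end{prop}
\begin{proof}
The components of $D$ are sections or lie in fibres, so they are rational. After blowing up nodes, we may assume that the sections are disjoint. Let $D^+$ be the union of $D$ and all singular fibres. It is an snc divisor.

We claim that $(X,D^+,\omega)$ is tame. Let $\Gamma\not\subset D$ be a component of a singular fibre. This fibre and the sections together form a tree. Since $D$ is connected, a branch of this tree at $\Gamma$ which begins with a component of $D$ must contain a section. Hence $\Gamma\cdot D\leq2$.

By Lemma \ref{moves}(b), we can therefore add, one at a time, all such curves that meet a null component, and the triple stays exact. By Lemma \ref{tame} it stays tame. The remaining components of $D^+$ have $\alpha=1$ and meet no null component. This proves the claim.

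Now contract $(-1)$-curves in fibres until all fibres are smooth. If a $(-1)$-curve meets two sections, it has multiplicity one, and we contract another one instead. So each contracted curve has valence at most $2$, the boundary remains snc, and the sections remain disjoint. Tameness is preserved. Indeed, valences do not increase, and a curve joining two null components would itself be null.

By Lemma \ref{inv}, we may thus assume that $X$ is a $\PP^1$-bundle, and that $D$ consists of $r$ fibres and one or two disjoint sections. Let $u_1,u_2$ be the weights of the sections, with $u_2=q$ if there is only one. Applying \eqref{wt} to a fibre gives $u_1u_2=1$.

Suppose that the sections are not null. A null fibre contributes $0$, since its self-intersection is zero. So, summing over the other fibres $F$ of $D$ and using \eqref{id},
$$\Phi(u)=\Big(q+1-r+\sum_Fw_F\Big)(q-1+w_1+w_2)=0.$$

Otherwise there are two sections and both are null. By tameness $r\in\{1,2\}$, and after adding a fibre we may assume that $r=2$. Let $u',u''$ be the weights of the two fibres, and let $-\kappa,\kappa$ be the self-intersections of the sections. Then $u'u''=u_1^\kappa$, and
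$$\Phi(u)=(q-1)(q-1+w'+w'')+w'w''\big([\kappa]_{u_1}+[-\kappa]_{1/u_1}\big).$$
The first summand is $w'w''(u_1^\kappa-1)$ by \eqref{id}. The second is $w'w''(1-u_1^\kappa)$.
\end{proof}

\begin{lem}\label{base}
Let $X'\to X$ be the minimal resolution of the base points of a pencil. If every horizontal exceptional curve has $\alpha\le0$, then $X'\to X$ is a sequence of admissible blow-ups.
\end{lem}
\begin{proof}
By minimality, there is a horizontal exceptional curve over each centre. If a centre lay outside the boundary, or at a smooth point of the boundary on a null component, then all exceptional curves over it would have $\alpha\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{van}]
By Lemmas \ref{tame}, \ref{moves}(a) and \ref{inv} and Proposition \ref{good}, it suffices to find a good ruling after admissible blow-ups. We distinguish cases according to the logarithmic Kodaira dimension $\bar\kappa$ of $U=X\setminus D$. We will often use that every complete curve meets $D$.

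\smallskip
\emph{Case $\bar\kappa=-\infty$.} By the theorem of Fujita, Miyanishi and Sugie \cite{Fu,MS}, a smooth affine surface with $\bar\kappa=-\infty$ contains an open set which is the product of $\mathbb A^1$ and a curve. Resolve the pencil defined by the projection to that curve. The general fibre meets the total transform of $D$, together with the exceptional curves, in exactly one point. So this divisor has a single horizontal component. It is a section, and it has $\alpha=-1$ by adjunction. Lemma \ref{base} applies, and the ruling is good.

\smallskip
\emph{Case $\bar\kappa=1$.} Take a multiple of $K_X+D$ with at least two independent sections. Its moving part has self-intersection zero, since $K_X+D$ is not big. So it is base point free and defines a fibration. For the same reason, the fixed part is vertical. Hence $(K_X+D)\cdot F=0$ for a general fibre $F$. As $D\cdot F>0$, we get $F\cong\PP^1$ and $D\cdot F=2$.

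If this ruling is not good, the horizontal part of $D$ is an irreducible curve $H$. It is null because $\sum\alpha_iD_i\cdot F=0$. But $(K_X+D)\cdot H>0$, which contradicts tameness.

\smallskip
\emph{Case $\bar\kappa=0$.} Choose $r$ such that $\omega^r$ is single-valued and $r(K_X+D)$ has a non-zero section $\theta$. Let $rG$ be the divisor of this section. The rational function $g=\omega^r/\theta$ has divisor $r(\sum\alpha_iD_i-G)$. It is not constant, because some $\alpha_i$ is negative.

The function $g$ is a unit on the affine surface $U_1=U\setminus G$. We have $\bar\kappa(U_1)\leq0$, since $K_X+(D+G)_{\rm red}$ is $\Q$-linearly equivalent to a divisor supported on $G$, and $G$ has Iitaka dimension zero. Let $X'\to X$ be the minimal resolution of $g$. Let $\varphi:X'\to\PP^1$ be the fibration given by the Stein factorization of $g$, and let $\Delta$ be the reduced preimage of $D\cup G$.

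For a dominant map from a surface to a curve with irreducible general fibre, $\bar\kappa$ of the surface is at least the sum of $\bar\kappa$ of the base and $\bar\kappa$ of the general fibre \cite{Kaw}. As $\varphi(U_1)$ omits at least two points, the general fibre of $\varphi|_{U_1}$ is an affine curve with $\bar\kappa\leq0$. So $F\cong\PP^1$ and $\Delta\cdot F\leq2$.

As a pluricanonical form on $X'$, $\theta$ has poles of order at most $r$, and it has no zeros or poles outside $\Delta$. Since $K_{X'}\cdot F=-2$, it follows that $\Delta\cdot F=2$, and that $\theta$ has a pole of order exactly $r$ along each horizontal component of $\Delta$. The function $g$ has order zero along these components, so they have $\alpha=0$. In particular, they lie over $D$.

By Lemma \ref{base}, we may now replace $X$ by $X'$, and define $G$ as before on the new surface. Then $D\cdot F=2$ and $G$ is vertical. If $\varphi$ is good, we are done. Assume instead that the horizontal part of $D$ is an irreducible null curve $H$. We construct a second ruling.

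By tameness, $H$ is rational and $G\cdot H=(K_X+D)\cdot H\leq0$. So $H$ is disjoint from $G$ and has valence $2$. Its neighbours $S_0$ and $S_\infty$ have opposite non-zero exponents. Near $H$, they are the zero and polar loci of $g$. Thus $g|_H$ vanishes at only one point and has a pole at only one point. It follows that the double cover $\varphi|_H$ is ramified at these two points, and hence nowhere else. The two fibres $F_0,F_\infty$ through them coincide near $H$ with $2S_0$ and $2S_\infty$.

No other fibre contains a component of $D$, since $D$ is connected. So every component of another fibre meets $H$. If such a fibre were singular, it would contain a curve $\Gamma$ with $\Gamma^2<0$ and $\Gamma\cdot D=\Gamma\cdot H=1$. By Lemma \ref{moves}(b), adding $\Gamma$ would give an exact triple in which $H$ has valence $3$. This is impossible, so all the other fibres are smooth.

In $F_0$ and $F_\infty$, contract successively any $(-1)$-curve which misses $H$, or which meets $H$ and only one other component of the fibre. Throughout, $H$ meets each of the two fibres transversally on a component of multiplicity $2$. Let $X_0$ be the resulting surface.

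In each of the two fibres of $X_0$, the only $(-1)$-curve is the component $S$ meeting $H$, and it has two neighbours, of multiplicity one. After contracting $S$, only these neighbours can be $(-1)$-curves. So both are, and they form the whole fibre. Therefore the fibre on $X_0$ consists of $S$ and two $(-2)$-curves.

Two more contractions in each of the two fibres lead to a $\PP^1$-bundle. There $H$ becomes a smooth rational bisection $\bar H$, with $\bar H^2=H^2+4$, where $H^2$ is computed on $X_0$. Adjunction gives $K+\bar H\equiv-F$ on this bundle, so $8=K^2=\bar H^2+4$. Hence $H^2=0$ on $X_0$.

Consequently $H$ is a fibre of a ruling of $X_0$. For this ruling, the two curves $S$ are sections and the four $(-2)$-curves are vertical. Since $D\subset H\cup F_0\cup F_\infty$, its pull-back to $X$ is a good ruling.
\end{proof}

\section{Proof of the strong monodromy conjecture}\label{final}

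\begin{proof}[Proof of Theorem \ref{main}]
Let $(X,D)$ be as in Section \ref{curves}, and set
$$w_i=\frac{\LL-1}{\LL^{\nu_i}T^{-N_i}-1},\qquad\Phi_X(T)=\sum_I[D_I^\circ]\prod_{i\in I}w_i .$$
Formula \eqref{zeta}, applied to the total space of $\cO(-1)$ over $X$, gives
\begin{equation}\label{Z}
Z_f(T)=\frac{\LL^{-3}(\LL-1)\,\Phi_X(T)}{1-\LL^{-3}T^d},\qquad Z_{f,0}(T)=\LL^{-3}T^d\,Z_f(T).
\end{equation}
Call a factor $1-\LL^{-\nu}T^N$ \emph{allowed} if $b_f(-\nu/N)=0$.

We use the following observation. Let $R$ be the quotient of an element of $\Z[\LL^{\pm1}][T]$ by a product of factors $1-\LL^{-\nu}T^N$. Suppose that, for every real $q>1$ and every factor which is not allowed, $R(q,T)$ has no pole on the circle $|T|=q^{\nu/N}$. Then $R$ can be written with allowed denominators only. Indeed, the product of the other factors has an invertible leading coefficient in $T$. The remainder of the numerator upon division by this product vanishes for all $q>1$, so it is zero.

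All exceptional curves are rational. So we can write
$$\Phi_X=\sum_{D_i\text{ not exceptional}}[D_i]\,(w_i-1)+\Psi(\LL,T),$$
where $\Psi$ is a quotient of the kind just considered. The first sum has allowed denominators by Lemma \ref{min}(b).

To treat $\Psi$, let $c>0$ satisfy $b_f(-c)\neq0$, and put $e_i=\nu_i-cN_i$. By Lemma \ref{min}(b), a curve with $e_i=0$ is exceptional and has valence at most $2$. Set $u_i(T)=q^{\nu_i}T^{-N_i}$. Since $\sum\nu_iD_i=K_{X/\PP^2}+D$ and $\sum N_iD_i$ is a pull-back, these numbers satisfy the relation in \eqref{wt} for every exceptional curve $\Gamma$ and every $T\neq0$.

In particular, if an exceptional curve of valence $1$ has $e=0$, its neighbour has $e=-1$. If one of valence $2$ has $e=0$, its two neighbours have opposite values of $e$. So two adjacent curves with $e=0$ would extend to a chain of such curves ending at an essential one, which is impossible. Hence the curves with $e_i=0$ are pairwise disjoint. Formula \eqref{reg} now shows that $\Psi(q,T)$ has no pole on $|T|=q^c$.

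By the observation, $\Phi_X$ has only allowed denominators. If $b_f(-3/d)=0$, then \eqref{Z} proves the first assertion.

Assume that $b_f(-3/d)\neq0$. By Proposition \ref{exact}, Theorem \ref{van} applies to $(X,D,\omega_f)$. So all the $D_i$ are rational, and $Z_f$ is itself a quotient as in the observation.

Let $q>1$ and $T_0^d=q^3$. For any curve $\Gamma\subset X$, let $\delta$ be the degree of $\mu_*\Gamma$. Then
$$\prod_iu_i(T_0)^{D_i\cdot\Gamma}=q^{(K_X+D)\cdot\Gamma}\,\big(q^3T_0^{-d}\big)^\delta=q^{(K_X+D)\cdot\Gamma},$$
so $u(T_0)$ is a weight. The null components are exceptional, so \eqref{reg} holds identically in $T$. Therefore, at $\LL=q$, the value of $\Phi_X$ at $T_0$ is the principal value $\Phi(u(T_0))$. This is zero by Theorem \ref{van}.

The zeros of $1-q^{-3}T^d$ are simple. By \eqref{Z}, $Z_f(q,T)$ thus has no pole on $|T|=q^{3/d}$. One more application of the observation proves the first assertion.

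In both cases, we have written $Z_f$ as a combination of classes of varieties, whose coefficients are rational functions of $\LL$ and $T$ with allowed denominators. Put $\LL=q$ and $T=q^{-s}$ in these coefficients, and expand in powers of $\log q$. The terms of the expansion are rational functions of $s$ with poles only at roots of $b_f$. The topological zeta functions are obtained from the constant terms, which proves the second assertion.
\end{proof}

\end{document}
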